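\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{lemmeSE}{Approximate Siegel lemma for $E$-values}
\newtheorem*{lemmeRoth}{Generalized Roth lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\K}{\mathbf{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\tr}{tr}

\title[Continued fractions and values of $E$-functions]{Continued fractions of low complexity and values of $E$-functions}
\author{Claude}
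\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\xi$ be a real number that is neither rational nor quadratic, and let $p(\xi,\ell)$ be the number of distinct blocks of length $\ell$ in its continued fraction. We prove that if $p(\xi,\ell)=O(\ell)$, then $\xi$ is transcendental over the field generated by the values of all $E$-functions at all algebraic points. This applies to automatic and to Sturmian continued fractions, and it extends Bugeaud's theorem on their transcendence over $\Q$. In particular, the continued fractions of $e^{3}$, $e^{\sqrt2}$ and $J_0(1)$ cannot be generated by a finite automaton. The proof combines the method of Roth and Schmidt with a new approximate Siegel lemma. For a linear system whose coefficients are values of $E$-functions, this lemma finds a vector of very small height in the space spanned by the approximate solutions.
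\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the continued fractions of the values of Siegel's $E$-functions, and of the numbers that are algebraic over such values. For a real irrational number $\xi=[a_0;a_1,a_2,\ldots]$, let $p(\xi,\ell)$ be the number, possibly infinite, of distinct blocks $a_{r+1}\cdots a_{r+\ell}$ with $r\ge0$. This \emph{complexity} is bounded exactly when $\xi$ is quadratic. The simplest non-periodic expansions satisfy $p(\xi,\ell)=O(\ell)$. Among them are the Sturmian ones, for which $p(\xi,\ell)=\ell+1$, and those generated by a finite automaton (Cobham~\cite{Cobham}). The problem is to show that a given constant has no expansion of this kind.

For algebraic numbers the question has a long history, which starts with Maillet and Baker~\cite{Baker62}. Queff\'elec~\cite{Queffelec} proved that the Thue--Morse continued fraction is transcendental, and Allouche, Davison, Queff\'elec \& Zamboni~\cite{ADQZ} treated the Sturmian case. After the criteria of Adamczewski \& Bugeaud~\cite{AB05}, Bugeaud~\cite{Bugeaud13} showed that $p(\xi,\ell)/\ell\to\infty$ for every real algebraic number of degree at least $3$. His proof uses Schmidt's subspace theorem, in which the linear forms must have algebraic coefficients.

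Much less is known for values of $E$-functions. A few of them, such as $e$ and $e^2$, have explicit expansions, but no pattern is known for $e^3$, $e^{\sqrt2}$ or $J_0(1)$. Fischler \& Rivoal proved that these values are never Liouville numbers~\cite{FR1}, and that the irrational ones have irrationality exponent $2$ when the function and the point are rational~\cite{FR2}. Adamczewski \& Faverjon~\cite{AF} recently obtained general measures of algebraic independence. Such measures exclude repetitions that are long enough to produce very good quadratic approximations. However, a bound $p(\xi,\ell)\le C\ell$ with $C$ large guarantees only short repetitions.

The most precise form of our result is given in the next section. Here is its main consequence.

\begin{theo}\label{theointro}
Let $\xi$ be a real number, neither rational nor quadratic, such that $p(\xi,\ell)=O(\ell)$. Then $\xi$ is transcendental over the field generated by the values of all $E$-functions at all algebraic points.
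\end{theo}

The statement can be read in two directions. On the one hand, the continued fractions of $e^3$, $e^{\sqrt2}$, $e+\sqrt2$, $\sin1$ and $J_0(1)$ are neither automatic nor Sturmian. On the other hand, let $\xi=[0;1,2,2,1,2,1,1,2,\ldots]$ be the Thue--Morse continued fraction, and let $\alpha_1,\ldots,\alpha_n$ be algebraic numbers that are linearly independent over $\Q$. Together with the Lindemann--Weierstrass theorem, Theorem~\ref{theointro} shows that $\xi,e^{\alpha_1},\ldots,e^{\alpha_n}$ are algebraically independent.

The combinatorial part of the proof follows Bugeaud, and the geometry of numbers follows Schmidt. The new ingredient is the lemma of \S\,\ref{sec:siegel}. It replaces Siegel's lemma in the construction of Schmidt's auxiliary polynomial, although the linear system to be solved now has transcendental coefficients. We describe its role in \S\,\ref{sec:outline}.

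\section{Main statement}

\subsection{Data}
An \emph{$E$-function} is a series $f=\sum_{k\ge0}c_kz^k/k!\in\Qb[[z]]$ with the following two properties. It satisfies a non-zero linear differential equation over $\Qb(z)$. There is a constant $C$ such that, for every $k$, the conjugates of $c_k$ have modulus at most $C^{k+1}$ and $c_0,\ldots,c_k$ have a common denominator at most $C^{k+1}$. We regard $\Qb$ as a subfield of $\C$. Let $\E$ be the ring of the numbers $f(\alpha)$, where $f$ is an $E$-function and $\alpha\in\Qb$. Let $\K$ be the algebraic closure in $\C$ of the field of fractions of $\E$.

\begin{defi}
A set $\mathcal X\subseteq\N$ is \emph{sparse} if there is a number $M$ such that, for every $A\ge1$,
\[
\limsup_{k\to\infty}\ \card\bigl(\mathcal X\cap[k,k+A]\bigr)\le M .
\]
\end{defi}

Since $M$ does not depend on $A$, a sparse set has density zero. Finite sets are sparse. So are subsets, translates and finite unions of sparse sets.

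\begin{theo}\label{theomain}
Let $\xi=[a_0;a_1,a_2,\ldots]$ be a real element of $\K$, neither rational nor quadratic, with bounded partial quotients. Let $C\ge1$, and let $\mathcal R_C$ be the set of $k\in\N$ for which there are integers $0\le r<s\le C2^k$ such that
\begin{equation}\label{eq:repetition}
a_{r+i}=a_{s+i}\qquad(1\le i\le 2^k).
\end{equation}
Then $\mathcal R_C$ is sparse.
\end{theo}

\begin{coro}\label{corodensity}
Let $\xi$ be a real element of $\K$, neither rational nor quadratic. For every $C\ge1$, the set of integers $\ell\ge1$ with $p(\xi,\ell)\le C\ell$ has logarithmic density zero.
\end{coro}

\begin{proof}
If the partial quotients are unbounded, this set is empty. Otherwise, suppose that $p(\xi,\ell)\le C\ell$ and $2^k\le\ell<2^{k+1}$. Two of the blocks $a_{r+1}\cdots a_{r+\ell}$ with $0\le r\le C\ell$ coincide, so $k\in\mathcal R_{2C}$. The set $\mathcal R_{2C}$ has density zero.
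\end{proof}

Theorem~\ref{theointro} follows at once from this corollary.

\subsection{Comments}
\begin{enumerate}
\item[1)] For algebraic $\xi$, Bugeaud~\cite{Bugeaud13} obtains the stronger conclusion that $p(\xi,\ell)/\ell$ tends to infinity. We do not prove this for all elements of $\K$. Corollary~\ref{corodensity} allows a set of exceptional lengths, which has no effect on Theorem~\ref{theointro}.
\item[2)] No hypothesis is made on the algebraic relations between the $E$-functions involved, on the singularities of their differential equations, or on the number field that contains their coefficients.
\item[3)] Along the way we prove a subspace theorem for linear forms with coefficients in $\K$ (Proposition~\ref{propsubspace}). It also has exceptional scales. In particular, it does not show that $e^{\sqrt2}$ has irrationality exponent $2$.
\item[4)] The use of approximations whose heights have controlled gaps goes back to Baker~\cite{Baker64}. Adamczewski \& Bugeaud~\cite{AB10} and Bugeaud~\cite{Bugeaud12} used such approximations to obtain transcendence measures for continued fractions. Here they serve to keep the degrees of the auxiliary polynomial bounded.
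\end{enumerate}

Throughout, $|y|$ is the largest modulus of the coordinates of a vector $y$, or of the coefficients of a polynomial or linear form $y$.

\section{Elements of the theory of $E$-functions}

\subsection{Differential systems}
The $E$-functions form a $\Qb$-algebra. It is stable under differentiation, under Galois conjugation of the coefficients, and under $z\mapsto\alpha z$ for $\alpha\in\Qb$. The coefficients of each $E$-function lie in a number field (see~\cite{Shidlovskii}). Let $\E_\Q$ be the ring of the values at $1$ of the $E$-functions in $\Q[[z]]$, and let $\F$ be its field of fractions.

We use the following theorem of Andr\'e~\cite[Theorems~4.2 and~4.3]{Andre}: \emph{every $E$-function is annihilated by an operator in $\Qb[z,\mathrm d/\mathrm dz]$ whose leading coefficient is a power of $z$.}

\begin{lemm}\label{lemmsystem}
The field $\K$ is algebraic over $\F$. Every finite subset of $\E_\Q$ consists of coordinates of a vector $f(1)$, where $f$ is a column of $E$-functions in $\Q[[z]]$ that satisfies
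\begin{equation}\label{eq:system}
z^cf'=Bf
\end{equation}
for some $c\in\N$ and some square matrix $B$ over $\Q[z]$.
\end{lemm}

\begin{proof}
An element of $\E$ is the value at $1$ of an $E$-function $g$ with coefficients in a Galois number field. Write $g=\sum_i\omega_ig_i$, where $(\omega_i)$ is a $\Q$-basis of that field and $g_i\in\Q[[z]]$. The $g_i$ are $\Qb$-linear combinations of the conjugates of $g$, so they are $E$-functions. Thus $g(1)$ is algebraic over $\F$.

Now let $g\in\Q[[z]]$ be an $E$-function. Apply a $\Q$-linear map $\Qb\to\Q$ that fixes $1$ to the coefficients of the operator given by Andr\'e's theorem. The resulting operator has rational coefficients, annihilates $g$ and has the same leading coefficient. Its companion system has the form~\eqref{eq:system}. For several functions, take the direct sum of the systems.
\end{proof}

\subsection{A Liouville inequality}
\begin{lemm}\label{lemmliouville}
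Let $\theta_1,\ldots,\theta_n\in\K$. There is $\kappa>0$ such that, for every $a\in\Z^n$, the number $a_1\theta_1+\cdots+a_n\theta_n$ is either zero or of modulus at least $(2|a|)^{-\kappa}$.
\end{lemm}

\begin{proof}
For elements of $\E$ this is due to Fischler \& Rivoal~\cite{FR1}. It is also the case of degree one in~\cite[Theorem~1.1]{AF}. In general, consider the norm form
\[
\mathrm N(a)=\prod_\sigma\bigl(a_1\sigma(\theta_1)+\cdots+a_n\sigma(\theta_n)\bigr),
\]
where $\sigma$ runs over the $\F$-embeddings of $\F(\theta_1,\ldots,\theta_n)$ in $\C$. Up to a fixed non-zero factor, $\mathrm N(a)$ is a linear combination of fixed elements of $\E_\Q$ whose coefficients are monomials in $a$. If $\sum_ja_j\theta_j\ne0$, then $\mathrm N(a)\ne0$, so $|\mathrm N(a)|$ is bounded below by a fixed negative power of $2|a|$. Each factor of $\mathrm N(a)$ is $O(|a|)$, and the lemma follows.
\end{proof}

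\subsection{Tame polynomials}\label{sec:tame}
In the next section, everything depends on a large integer $N$. We call a polynomial $F\in\Q[z]$, depending on $N$, \emph{tame} if there is a constant $C\ge2$, independent of $N$, such that
\begin{enumerate}
\item[(i)] $\deg F\le CN$;
\item[(ii)] $|F^{(k)}(0)|\le C^N$ for all $k\ge0$;
\item[(iii)] the numbers $F^{(k)}(0)$ have a common denominator at most $C^N$.
\end{enumerate}
A polynomial that does not depend on $N$ is tame. The derivative of a tame polynomial is tame, and so is the sum of two tame polynomials. The same holds for their product, because the binomial coefficients in Leibniz's formula contribute at most a factor $2^{2CN}$.

\begin{lemm}\label{lemmtame}
If $F$ is tame and non-zero, then $\ord_{z=1}F=O(N/\log N)$.
\end{lemm}

\begin{proof}
Write $F=z^k(z-1)^mG$ with $G(0)G(1)\ne0$. By (i) and (iii),
\[
|G(0)|=\frac{|F^{(k)}(0)|}{k!}\ge C^{-N}(CN)^{-k}.
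\]
By (ii), we have $|F(z)|\le C^Ne^N$ on the circle $|z|=N$. The maximum principle then gives $|G(0)|\le C^Ne^NN^{-k}(N-1)^{-m}$. Hence $(N-1)^m\le e^NC^{2N+k}$, with $k\le CN$.
\end{proof}

\section{An approximate Siegel lemma}\label{sec:siegel}

\subsection{Statement}
Let $\Lambda_1,\ldots,\Lambda_\mu$ be linear forms in $\nu$ variables, with $\mu$ much smaller than $\nu$. If their coefficients lie in a number field of degree less than $\nu/\mu$, they have a non-zero common integer zero. If the coefficients are arbitrary complex numbers, the box principle only provides non-zero solutions $y\in\Z^\nu$ of
\begin{equation}\label{eq:approx}
|y|\le X^\eta,\qquad \max_{1\le j\le\mu}|\Lambda_j(y)|\le X^{-1},
\end{equation}
where $\eta$ has the order of $\mu/\nu$. In general this exponent cannot be lowered, and it is too large for Roth's lemma. For coefficients in $\K$ we find a much smaller vector. It need not satisfy~\eqref{eq:approx}, but it is a linear combination of vectors that do.

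\begin{lemmeSE}
Let $0<\eta\le1$. Let $\Lambda_1,\ldots,\Lambda_\mu$ be linear forms in $\nu\ge1$ variables, with coefficients in a subfield of $\K$ of finite degree $d$ over $\F$. Assume that
\[
32\,d\mu\le\eta\nu .
\]
Then, for every sufficiently large real $X$, the $\Q$-vector space spanned by the integer solutions of~\eqref{eq:approx} contains a vector $y^*\in\Z^\nu\setminus\{0\}$ with
\[
\log|y^*|=O\Bigl(\frac{\log X}{\log\log X}\Bigr).
\]
The implied constant and the threshold for $X$ depend on the forms and on $\eta$.
\end{lemmeSE}

The proof starts with Siegel's construction of Pad\'e-type approximants. We add variables that follow the dual differential system, so that the number of equations does not grow with the number of distinct coefficients of the forms. This device comes from Chudnovsky's graded Pad\'e approximations~\cite{Chudnovsky}; see also~\cite{FR2}. Lemma~\ref{lemmtame} takes the place of Shidlovskii's lemma.

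\subsection{Proof of the lemma}
We may assume that $\mu\ge1$. Choose a basis of the field of coefficients over $\F$ and clear denominators. Each $\Lambda_j$ then becomes a fixed complex linear combination of $d$ forms with coefficients in $\E_\Q$. Call these new forms $\Lambda'_1,\ldots,\Lambda'_{d\mu}$. By Lemma~\ref{lemmsystem} we can write
\[
\Lambda'_j=\sum_{u=1}^rf_u(1)\Lambda_{j,u},
\]
where $f={}^{\mathrm t}(f_1,\ldots,f_r)$ satisfies~\eqref{eq:system} and the forms $\Lambda_{j,u}$ have integer coefficients.

Put $s=\lceil7/\eta\rceil$. Then $s\le8/\eta$, so $4sd\mu\le\nu$. Let $N$ be the largest integer with $N^{3N}\le X^\eta$. We have $N^{3N}=X^{\eta+o(1)}$ and $(s-3)\eta/3\ge4/3$. Therefore, for large $X$,
\begin{equation}\label{eq:N}
N^{-(s-3)N}\le X^{-5/4}\qquad\text{and}\qquad N=O\Bigl(\frac{\log X}{\log\log X}\Bigr).
\end{equation}
The constants $c_1,c_2,\ldots$ below do not depend on $N$.

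\subsubsection*{Step 1. Approximants at the origin}
Let $x=(x_{u,v})$ be an $r\times r$ matrix of indeterminates, and put $M=r^2$. We look for a vector
\[
P(z,x)=\sum_{k=0}^{N-1}P_k(x)\frac{z^k}{k!},
\]
where each $P_k\in\Z[x]^\nu$ is homogeneous of degree $M$. We require that the series
\[
R_j(z,x)=\sum_{u=1}^r\bigl(xf(z)\bigr)_u\,\Lambda_{j,u}\bigl(P(z,x)\bigr)\qquad(1\le j\le d\mu)
\]
be divisible by $z^{sN}$.

Let $S$ be the number of monomials of degree $M$ in $x$. The number of monomials of degree $M+1$ is $S(M+r^2)/(M+1)\le2S$. So there are $\nu NS$ unknowns and at most $2sd\mu NS\le\nu NS/2$ equations. Write the equations as $\partial_z^kR_j(0,x)=0$ for $k<sN$, and clear denominators. Their coefficients are then integers bounded by $c_1^N$. Siegel's lemma gives a solution $P\ne0$ in which the coefficients of the $P_k$ are bounded by $c_2^N$.

In particular, the coefficients of $P$, viewed as a polynomial in $x$, are tame. Moreover, the coefficients of $\partial_z^kR_j(0,x)$ are bounded by $c_3^{N+k}$ for every $k$, and they vanish for $k<sN$. Hence, for $|z|\le2$, the coefficients of the polynomial $R_j(z,\cdot)$ are bounded by $c_4^N/(sN)!$.

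\subsubsection*{Step 2. A curve of approximate solutions}
Put $z=1+t$. Let $Y\in\mathrm M_r(\Q[[t]])$ be the solution of
\[
z^cY'=-YB,\qquad Y(0)=\mathrm I_r .
\]
It converges for $|t|<1$. The derivative of $Y(t)f(1+t)$ is zero, so
\begin{equation}\label{eq:constant}
Y(t)f(1+t)=f(1).
\end{equation}
Choose a multi-index $\alpha$ of minimal length such that
\[
\Phi(t):=(\partial_x^\alpha P)\bigl(1+t,Y(t)\bigr)\in\Q[[t]]^\nu
\]
is non-zero. It exists and has length at most $M$, because some derivative of order $M$ of $P$ with respect to $x$ is a non-zero element of $\Q[z]^\nu$.

Apply $\partial_x^\alpha$ to $R_j$ and substitute $x=Y(t)$. The terms that involve a lower derivative of $P$ vanish, by minimality of $\alpha$. By~\eqref{eq:constant}, what remains is
\[
(\partial_x^\alpha R_j)\bigl(1+t,Y(t)\bigr)=\Lambda'_j\bigl(\Phi(t)\bigr).
\]
For $|t|\le1/2$ we therefore have
\begin{equation}\label{eq:Phi}
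|\Phi(t)|\le c_5^N\qquad\text{and}\qquad|\Lambda'_j(\Phi(t))|\le c_5^N/(sN)!\,.
\end{equation}

Let $b$ be a common denominator of the coefficients of the entries of $B$. The ring generated over $\Z[z,z^{-1}]$ by the entries of $Y$ is stable under $b\,\mathrm d/\mathrm dt$. Its elements take integer values at $t=0$, and it contains the coordinates of $N!\,\Phi$. Thus the vectors
\[
y_k=N!\,b^k\,\Phi^{(k)}(0)\qquad(0\le k\le N)
\]
belong to $\Z^\nu$. Cauchy's inequalities, \eqref{eq:Phi} and the bound $(sN)!\ge(N/e)^{sN}$ give, for large $N$,
\[
|y_k|\le c_6^NN!^2\le N^{3N},\qquad |\Lambda'_j(y_k)|\le \frac{c_6^NN!^2}{(sN)!}\le N^{-(s-3)N}.
\]
By~\eqref{eq:N}, the vectors $y_0,\ldots,y_N$ are solutions of~\eqref{eq:approx} when $X$ is large.

\subsubsection*{Step 3. A bound for orders of vanishing}
We show that, for large $N$, every rational linear form $\psi$ with $\psi(\Phi)\ne0$ satisfies
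\begin{equation}\label{eq:order}
\ord_{t=0}\psi(\Phi)\le N .
\end{equation}
The threshold for $N$ will not depend on $\psi$.

Let $\mathcal M\subseteq\Q[[t]]$ be the $\Q[z]$-module generated by the monomials of degree at most $M$ in the entries of $Y$. It does not depend on $N$, and it is stable under the derivation $\nabla=z^c\,\mathrm d/\mathrm dt$. Being finitely generated and torsion-free, it has a basis $g_1,\ldots,g_\rho$. Write
\begin{equation}\label{eq:coordinates}
\Phi=A_1(z)g_1+\cdots+A_\rho(z)g_\rho,\qquad A_i\in\Q[z]^\nu .
\end{equation}
The entries of the $A_i$ are $\Q[z]$-linear combinations of the coefficients of $P$, viewed as a polynomial in $x$. These combinations depend only on $\alpha$, which takes finitely many values. So the entries of the $A_i$ are tame. By \S\,\ref{sec:tame}, the $\nu\rho$ coordinates of $\nabla^i\Phi$ in the free module $\mathcal M^\nu$ are also tame for $0\le i\le\nu\rho$.

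Let $m$ be the least integer such that $\Phi,\nabla\Phi,\ldots,\nabla^m\Phi$ are linearly dependent over $\Q(z)$. Then $1\le m\le\nu\rho$, and the $\Q(z)$-span of $\Phi,\ldots,\nabla^{m-1}\Phi$ is stable under $\nabla$. Let $\Delta$ be a non-zero $m\times m$ minor of the matrix of coordinates of these $m$ vectors. It is a tame polynomial. For every $k\ge0$, the vector $\nabla^k\Phi$ lies in this span and has polynomial coordinates. Cramer's rule gives
\begin{equation}\label{eq:cramer}
\Delta\,\nabla^k\Phi\in\Q[z]\,\Phi+\cdots+\Q[z]\,\nabla^{m-1}\Phi .
\end{equation}
Take $k=\ord_{t=0}\psi(\Phi)$ and apply $\psi$ to~\eqref{eq:cramer}. Since $z$ is a unit of $\Q[[t]]$, the series $\nabla^k\psi(\Phi)$ has order zero. The right-hand side has order at least $k-m+1$. Lemma~\ref{lemmtame} now yields
\[
k\le\nu\rho+\ord_{z=1}\Delta=O(N/\log N),
\]
which proves~\eqref{eq:order}.

\subsubsection*{Step 4. The small vector}
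Let $\psi$ be a rational linear form that vanishes at $y_0,\ldots,y_N$. By~\eqref{eq:order} we have $\psi(\Phi)=0$. The $g_i$ are linearly independent over $\Q[z]$, so~\eqref{eq:coordinates} gives $\psi(A_i)=0$ for all $i$. It follows that all the vectors $A_i^{(k)}(0)\in\Q^\nu$ lie in the span of $y_0,\ldots,y_N$. One of them is non-zero, because $\Phi\ne0$. By tameness, it has a non-zero multiple $y^*\in\Z^\nu$ with $|y^*|\le c_7^N$. The second estimate in~\eqref{eq:N} completes the proof.\qed

\section{Proof of Theorem~\ref{theomain}}

\subsection{Outline of the proof}\label{sec:outline}
Let $n\ge2$ and $0<\delta\le1$. Let $L_1,\ldots,L_n$ be linearly independent linear forms in $n$ variables with coefficients in $\K\cap\R$. For $k\in\N$ and $Q=\exp(2^k)$, a \emph{$(k,\delta)$-box} is a set
\[
\Pi=\{x\in\R^n\,;\ |L_j(x)|\le\rho_j\text{ for }1\le j\le n\}
\]
whose radii satisfy
\[
Q^{-1}\le\rho_j\le Q\qquad\text{and}\qquad\rho_1\cdots\rho_n\le Q^{-\delta}.
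\]

\begin{prop}\label{propsubspace}
There are a sparse set $\mathcal X\subseteq\N$ and a finite set $\mathcal T$ of proper subspaces of $\Q^n$ with the following property. If $k\notin\mathcal X$ and $\Pi$ is a $(k,\delta)$-box, then $\Pi\cap\Z^n$ is contained in a member of $\mathcal T$.
\end{prop}

A repetition~\eqref{eq:repetition} produces an integer point in a box of dimension $4$, and two applications of this proposition give Theorem~\ref{theomain}. As in Schmidt's work~\cite{Schmidt}, the proposition reduces to the case of boxes whose integer points span a hyperplane.

We then consider $m$ such boxes, at scales $k_1<\cdots<k_m$ that are well separated but lie in an interval of bounded length. The conditions on the auxiliary polynomial form a linear system of bounded size with coefficients in $\K$. Every approximate solution of this system vanishes, with many derivatives, on the product of the $m$ hyperplanes. This property is linear, so it passes to the polynomial of very small height given by \S\,\ref{sec:siegel}. That contradicts Roth's lemma.

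\subsection{Reductions}

\subsubsection{Proposition~\ref{propsubspace} implies Theorem~\ref{theomain}}
The four linear forms below are those of Bugeaud~\cite{Bugeaud13}. We may assume that $a_0=0$. Let $a$ be an upper bound for the partial quotients, and let $p_r/q_r$ be the convergents of $\xi$, with $p_{-1}=1$ and $q_{-1}=0$. Put
\[
M_r=\begin{pmatrix}p_{r-1}&p_r\\ q_{r-1}&q_r\end{pmatrix}
=\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\cdots\begin{pmatrix}0&1\\1&a_r\end{pmatrix},
\qquad \xi_r=[0;a_{r+1},a_{r+2},\ldots].
\]
For the column vectors $\mathsf e={}^{\mathrm t}(\xi,1)$ and $\mathsf e'={}^{\mathrm t}(1,0)$ we have
\begin{equation}\label{eq:inverse}
M_r^{-1}\mathsf e=\frac1{q_r+q_{r-1}\xi_r}\begin{pmatrix}\xi_r\\1\end{pmatrix},
\qquad M_r^{-1}\mathsf e'=\pm\begin{pmatrix}q_r\\-q_{r-1}\end{pmatrix}.
\end{equation}
Identify a bilinear form $\beta$ on $\R^2$ with its matrix $(\beta_{i,j})\in\R^4$, and set
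\[
L_1(\beta)=\beta(\mathsf e,\mathsf e),\quad L_2(\beta)=\beta(\mathsf e',\mathsf e),\quad
L_3(\beta)=\beta(\mathsf e,\mathsf e'),\quad L_4(\beta)=\beta(\mathsf e',\mathsf e').
\]
These linear forms are independent, and their coefficients lie in $\Z[\xi]$.

Let $k\in\mathcal R_C$ and $\ell=2^k$. Among the pairs $0\le r<s\le C\ell$ that satisfy~\eqref{eq:repetition}, choose one with $r$ minimal. Then $r=0$ or $a_r\ne a_s$. The numbers $\xi_r$ and $\xi_s$ share $\ell$ partial quotients, and they are distinct because $\xi$ is not quadratic. Hence $0<|\xi_r-\xi_s|\le2^{-\ell}$. The bilinear form
\[
\beta_k(u,v)=\det\bigl(M_r^{-1}u,\,M_s^{-1}v\bigr)
\]
has integer coefficients, and~\eqref{eq:inverse} gives
\begin{equation}\label{eq:four}
\begin{aligned}
0<|L_1(\beta_k)|&\le\frac{2^{-\ell}}{q_rq_s},&\qquad
\frac{q_r}{2q_s}\le|L_2(\beta_k)|&\le\frac{2q_r}{q_s},\\
\frac{q_s}{2q_r}\le|L_3(\beta_k)|&\le\frac{2q_s}{q_r},&\qquad
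|L_4(\beta_k)|=|q_rq_{s-1}-q_{r-1}q_s|&\le q_rq_s .
\end{aligned}
\end{equation}

We need two more facts. First, $a_i+1/(a+1)\le q_i/q_{i-1}\le a_i+1$ for $i\ge2$. If $r\ge2$, then $a_r\ne a_s$, and therefore
\begin{equation}\label{eq:L4}
|L_4(\beta_k)|\ge\frac{q_{r-1}q_{s-1}}{a+1}\ge\frac{q_rq_s}{(a+1)^3}.
\end{equation}
Secondly, $\beta_k$ is not symmetric. Indeed, the matrix $W=M_r^{-1}M_s$ has positive trace, and
\[
\beta_k(M_su,M_sv)-\beta_k(M_sv,M_su)=\det(Wu,v)+\det(u,Wv)=\tr(W)\det(u,v).
\]

The product of the four upper bounds in~\eqref{eq:four} is $4\cdot2^{-\ell}$, and $q_s\le(a+1)^{C\ell}$. So there is an integer $k_0\ge0$, depending only on $a$ and $C$, such that for large $k$ these bounds are the radii of a $(k+k_0,2^{-k_0-1})$-box.

Suppose that $\mathcal R_C$ is not sparse. By Proposition~\ref{propsubspace}, there are a non-zero rational linear form $\varphi(\beta)=\sum_{i,j}\varphi_{i,j}\beta_{i,j}$ and a subset $\mathcal R'\subseteq\mathcal R_C$, not sparse, such that $\varphi(\beta_k)=0$ for $k\in\mathcal R'$. Write $\varphi=b_1L_1+\cdots+b_4L_4$ with real $b_j$. Evaluating at the bilinear form $(u_1-\xi u_2)(v_1-\xi v_2)$, we find
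\[
b_4=\varphi_{1,1}-(\varphi_{1,2}+\varphi_{2,1})\xi+\varphi_{2,2}\xi^2 .
\]
If $b_4$ were zero, then $\varphi$ would be a multiple of $\beta_{1,2}-\beta_{2,1}$, because $1,\xi,\xi^2$ are linearly independent over $\Q$. The forms $\beta_k$, $k\in\mathcal R'$, would then be symmetric. Hence $b_4\ne0$. For $k\in\mathcal R'$ it follows that $|L_4(\beta_k)|=O(q_s/q_r)$, and~\eqref{eq:L4} shows that $r$ is bounded on $\mathcal R'$. Since $0<|\xi_r-\xi_s|\le2^{-\ell}$, the integer $s$ tends to infinity with $k\in\mathcal R'$.

Because $b_4\ne0$, the forms $L_1,L_2,L_3$ are independent on $\ker\varphi$. The product of the first three upper bounds in~\eqref{eq:four} is at most $4\cdot2^{-\ell}$. We apply Proposition~\ref{propsubspace} again, in a basis of the lattice $\Z^4\cap\ker\varphi$. It gives a rational form $\varphi'$, independent of $\varphi$, such that $\varphi'(\beta_k)=0$ for infinitely many $k\in\mathcal R'$. Eliminating $L_4$ between $\varphi$ and $\varphi'$, we get a non-trivial relation
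\[
b_1'L_1(\beta_k)+b_2'L_2(\beta_k)+b_3'L_3(\beta_k)=0
\]
with fixed real coefficients, valid for these $k$. But by~\eqref{eq:four}, the numbers $L_1(\beta_k),L_2(\beta_k),L_3(\beta_k)$ are non-zero, and both quotients $L_1(\beta_k)/L_2(\beta_k)$ and $L_2(\beta_k)/L_3(\beta_k)$ tend to zero. This is a contradiction, so $\mathcal R_C$ is sparse.

\subsubsection{Reduction to hyperplanes}
We return to the general forms $L_1,\ldots,L_n$ of \S\,\ref{sec:outline}. We say that a hyperplane of $\Q^n$ \emph{occurs at scale $k$} if it is spanned by $n-1$ integer points of one $(k,\delta)$-box.

\begin{prop}\label{prophyperplanes}
There is a finite set $\mathcal H$ of hyperplanes of $\Q^n$ such that the scales at which some hyperplane outside $\mathcal H$ occurs form a sparse set.
\end{prop}

To deduce Proposition~\ref{propsubspace} we use Davenport's lemma, in the form given by Evertse~\cite{Evertse}. We recall the proof, since we need the constant to be independent of the linear forms.

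\begin{lemm}\label{lemmdavenport}
Let $x_1,\ldots,x_n$ be a basis of a real vector space, and let $F_1,\ldots,F_n$ be a basis of its dual. Suppose that $|F_i(x_j)|\le\lambda_j$ for all $i,j$, where $\lambda_1\le\cdots\le\lambda_n$. Then there are a permutation $\pi$ and vectors $y_j\in x_j+\Z x_1+\cdots+\Z x_{j-1}$ such that
\[
|F_{\pi(i)}(y_j)|\le c(n)\min(\lambda_i,\lambda_j)\qquad(1\le i,j\le n),
\]
where $c(n)$ depends only on $n$.
\end{lemm}

\begin{proof}
We argue by induction, the case $n=1$ being clear. On the span $V$ of $x_1,\ldots,x_{n-1}$, the forms $F_i$ satisfy one linear relation, unique up to a scalar. Let $\pi(n)$ be the index of a coefficient of largest modulus in this relation. On $V$, the other $n-1$ forms are independent, and $F_{\pi(n)}$ is a linear combination of them with coefficients in $[-1,1]$. The induction hypothesis gives $\pi(1),\ldots,\pi(n-1)$ and $y_1,\ldots,y_{n-1}$. We also get $F_{\pi(n)}(y_j)=O(\lambda_j)$ for $j<n$.

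Let $v=\sum_{j<n}t_jy_j$ be the point of $V$ with $F_{\pi(i)}(v)=F_{\pi(i)}(x_n)$ for all $i<n$. Then $F_{\pi(n)}(x_n-v)=O(\lambda_n)$. The vector
\[
y_n=x_n-\sum_{j<n}\lfloor t_j\rfloor y_j=(x_n-v)+\sum_{j<n}\bigl(t_j-\lfloor t_j\rfloor\bigr)y_j
\]
satisfies the remaining inequalities.
\end{proof}

\begin{proof}[Proposition~\ref{prophyperplanes} implies Proposition~\ref{propsubspace}]
Here the implied constants depend only on the forms. Let $k$ be large, let $Q=\exp(2^k)$, and let $\Pi$ be a $(k,\delta)$-box that contains a non-zero integer point. Let $\lambda_1\le\cdots\le\lambda_n$ be its successive minima, attained at independent integer points $x_1,\ldots,x_n$. The bounds on the radii give $Q^{-1}\ll\lambda_1\le\lambda_n\ll Q$. By Minkowski's second theorem,
\begin{equation}\label{eq:minkowski}
\lambda_1\cdots\lambda_n\,\rho_1\cdots\rho_n\asymp1,
\end{equation}
so $\lambda_n\gg Q^{\delta/n}$. Let $r$ be the largest index with $\lambda_r\le1$. There is an index $p$ with $r\le p<n$ and $\lambda_p/\lambda_{p+1}\ll Q^{-\delta/n^2}$. The subspace $T$ spanned by $x_1,\ldots,x_p$ contains $\Pi\cap\Z^n$.

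Apply Lemma~\ref{lemmdavenport} to the forms $F_i=L_i/\rho_i$. For a subset $I$ of $\{1,\ldots,n\}$ with $n-p$ elements, put
\[
L_I=\bigwedge_{i\in I}L_{\pi(i)},\qquad y_I=\bigwedge_{i\in I}y_i,\qquad \rho_I=\prod_{i\in I}\rho_{\pi(i)}\lambda_i .
\]
Let $I_0=\{p+1,\ldots,n\}$. Expanding the determinants, we get $|L_I(y_J)|\ll\rho_I$ for all $I$ and $J$. If $J\ne I_0$, then $J$ contains an index at most $p$, and so
\[
|L_{I_0}(y_J)|\ll\rho_{I_0}\,\lambda_p/\lambda_{p+1}.
\]
Thus the integer points $y_J$, $J\ne I_0$, lie in a box of $\bigwedge^{n-p}\R^n$ defined by the forms $L_I$. Its radii are $\gg Q^{-2n}$ and $\ll Q^{2n}$. By~\eqref{eq:minkowski}, their product is $\ll Q^{-\delta/n^2}$. Fix an integer $k_0$ with $2^{k_0}>2n$, and put $\delta'=\delta/(2^{k_0+1}n^2)$. For large $k$, this box is a $(k+k_0,\delta')$-box.

Up to order and signs, the forms $L_I$ depend only on $p$. They are independent and have coefficients in $\K\cap\R$. We apply Proposition~\ref{prophyperplanes} to them, for each $p$. It shows that, for $k$ outside a sparse set, the hyperplane spanned by the $y_J$, $J\ne I_0$, belongs to a finite set. This hyperplane is the kernel of $\omega\mapsto\omega\wedge y_1\wedge\cdots\wedge y_p$, so it determines $T$.
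\end{proof}

The rest of the article proves Proposition~\ref{prophyperplanes}.

\subsection{Heights of the hyperplanes}
If a hyperplane $H$ of $\Q^n$ is the kernel of a primitive integer form $\psi$, we put $h(H)=\log|\psi|$.

\begin{lemm}\label{lemmheight}
There are a finite set $\mathcal H$ of hyperplanes and a constant $c_0>0$ such that, for large $k$, every hyperplane $H\notin\mathcal H$ that occurs at scale $k$ satisfies $h(H)\ge c_02^k$.
\end{lemm}

\begin{proof}
Let $v_1,\ldots,v_n\in\K^n$ be the basis dual to $L_1,\ldots,L_n$. For each $J\subseteq\{1,\ldots,n\}$, choose, if there is one, a non-zero integer form $\psi_J$ that vanishes at all the $v_j$ with $j\notin J$. Let $\mathcal H$ be the set of the kernels of the $\psi_J$.

Let $H=\ker\psi$, with $\psi$ primitive, be spanned by integer points $x_1,\ldots,x_{n-1}$ of a $(k,\delta)$-box. Put $Q=\exp(2^k)$. The form $\det(x_1,\ldots,x_{n-1},\cdot)$ is a non-zero integer multiple of $\psi$. Hence
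\[
|\psi(v_j)|\ll\prod_{i\ne j}\rho_i\le Q^{-\delta}/\rho_j\qquad(1\le j\le n).
\]
Let $J$ be the set of $j$ with $\psi(v_j)\ne0$. If $\rho_j\ge Q^{-\delta/2}$ for some $j\in J$, then $0<|\psi(v_j)|\ll Q^{-\delta/2}$. Lemma~\ref{lemmliouville} then gives $h(H)\ge c_0\log Q$. Otherwise, the integers
\[
\psi_J(x_i)=\sum_{j\in J}\psi_J(v_j)L_j(x_i)
\]
are $O(Q^{-\delta/2})$, hence zero for large $k$. In that case $H=\ker\psi_J\in\mathcal H$.
\end{proof}

\subsection{Multiplicity lemma}
Let $w_1,\ldots,w_m$ be blocks of $n$ variables each, and let $D=(D_1,\ldots,D_m)$ be a tuple of positive integers. Let $\mathcal P_D$ be the space of polynomials with rational coefficients that are homogeneous of degree $D_i$ in $w_i$ for each $i$. A multi-index $I=(I_1,\ldots,I_m)\in(\N^n)^m$ is \emph{light} if
\[
\sum_{i=1}^m\frac{I_{i,1}+\cdots+I_{i,n}}{D_i}\le1 .
\]
We use Roth's lemma in the form due to Schmidt. The following statement is a special case of~\cite[Lemma~7.5.19]{BG}; see also~\cite[Chapter~VI]{Schmidt}.

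\begin{lemmeRoth}
There are an integer $g\ge1$ and a constant $C_0$, depending only on $m$ and $n$, with the following property. Let $P\in\mathcal P_D$ be non-zero with integer coefficients, and let $H_1,\ldots,H_m$ be hyperplanes of $\Q^n$. Assume that
\[
D_i\ge2^gD_{i+1}\quad(1\le i<m),\qquad D_i\,h(H_i)\ge C_0(\log|P|+D_1)\quad(1\le i\le m).
\]
Then there is a light multi-index $I$ such that $\partial^IP$ does not vanish identically on $H_1\times\cdots\times H_m$.
\end{lemmeRoth}

\subsection{Choice of parameters}
Let $d$ be the degree over $\F$ of the field generated over $\F$ by the coefficients of $L_1,\ldots,L_n$. It is finite by Lemma~\ref{lemmsystem}. Put
\[
\varepsilon=\frac{\delta}{8n},\qquad m=\Bigl\lceil\frac{4d}{\varepsilon^3}\Bigr\rceil ,
\]
and let $g$ and $C_0$ be given by the generalized Roth lemma. Let $\mathcal H$ be the set given by Lemma~\ref{lemmheight}, and let $\mathcal X$ be the set of scales at which some hyperplane outside $\mathcal H$ occurs.

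Suppose that $\mathcal X$ is not sparse. Then, for some $A$, there are intervals $[k,k+A]$ with $k$ arbitrarily large that contain at least $mg$ elements of $\mathcal X$. So there are elements $k_1<\cdots<k_m$ of $\mathcal X$, with $k_1$ as large as we wish, such that
\[
k_{i+1}-k_i\ge g\quad(1\le i<m)\qquad\text{and}\qquad k_m-k_1\le A .
\]
Set $U=2^{k_m}$ and $D_i=2^{k_m-k_i}$. Then
\begin{equation}\label{eq:degrees}
D_i2^{k_i}=U,\qquad D_i\ge2^gD_{i+1},\qquad D_1\le2^A .
\end{equation}
From now on, the implied constants depend on the forms, on $\delta$ and on $A$, but not on $U$.

For each $i$, choose a hyperplane $H_i\notin\mathcal H$ spanned by integer points $x_{i,1},\ldots,x_{i,n-1}$ of a $(k_i,\delta)$-box. Write the radii of this box as $\rho_{i,j}=\exp(\gamma_{i,j}U/D_i)$. By definition of a box,
\begin{equation}\label{eq:gamma}
|\gamma_{i,j}|\le1\qquad\text{and}\qquad\frac1n\sum_{j=1}^n\gamma_{i,j}\le-8\varepsilon .
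\end{equation}

\subsection{Construction of the auxiliary polynomials}\label{sec:construction}
Let $\mathcal J$ be the set of $J\in(\N^n)^m$ with $J_{i,1}+\cdots+J_{i,n}=D_i$ for all $i$. Its cardinality is $\nu=\dim\mathcal P_D$. Every $P\in\mathcal P_D$ has a unique expansion
\begin{equation}\label{eq:expansion}
P=\sum_{J\in\mathcal J}\Lambda_J(P)\prod_{i,j}L_j(w_i)^{J_{i,j}} .
\end{equation}
Each $\Lambda_J$ is a linear form in the $\nu$ coefficients of $P$. Its own coefficients lie in the extension of $\F$ of degree $d$ considered above. Put
\[
\gamma(J)=\sum_{i=1}^m\ \sum_{j=1}^n\frac{\gamma_{i,j}J_{i,j}}{D_i},
\]
and let $\mathcal J'$ be the set of $J\in\mathcal J$ with $\gamma(J)>-4\varepsilon m$.

Choose $J$ uniformly at random in $\mathcal J$. The $m$ inner sums in $\gamma(J)$ are then independent and take values in $[-1,1]$. By symmetry each $J_{i,j}$ has mean $D_i/n$, so by~\eqref{eq:gamma} each inner sum has mean at most $-8\varepsilon$. Chebyshev's inequality and the choice of $m$ give
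\[
\frac{\card\mathcal J'}{\nu}\le\frac{m}{(4\varepsilon m)^2}\le\frac{\varepsilon}{64d}\,.
\]
The approximate Siegel lemma therefore applies to the forms $\Lambda_J$, $J\in\mathcal J'$, with $\eta=\varepsilon/2$ and $X=e^{2mU}$. By~\eqref{eq:degrees}, there are only finitely many possible pairs $(D,\mathcal J')$, hence only finitely many systems of forms. So the constants in the lemma can be chosen independently of $k_1,\ldots,k_m$ and of the boxes.

Call \emph{auxiliary} a polynomial $P\in\mathcal P_D$ with integer coefficients such that
\begin{equation}\label{eq:auxiliary}
|P|\le e^{\varepsilon mU}\qquad\text{and}\qquad|\Lambda_J(P)|\le e^{-2mU}\quad(J\in\mathcal J').
\end{equation}
For large $U$, the lemma gives a non-zero polynomial $P^*\in\mathcal P_D$ with integer coefficients that is a linear combination of auxiliary polynomials and satisfies
\begin{equation}\label{eq:small}
\log|P^*|\ll U/\log U .
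\end{equation}

\subsection{Vanishing of the derivatives}
\begin{lemm}\label{lemmvanishing}
Let $U$ be large. If $P$ is auxiliary and $I$ is light, then $\partial^IP$ vanishes identically on $H_1\times\cdots\times H_m$.
\end{lemm}

\begin{proof}
Consider the points $w_i=\sum_{l=1}^{n-1}t_{i,l}x_{i,l}$, where the $t_{i,l}$ are integers between $0$ and $D_i$. They satisfy $|L_j(w_i)|\ll\rho_{i,j}$. At these points, the product indexed by $J$ in~\eqref{eq:expansion} is $\ll e^{\gamma(J)U}$.

A differentiation with respect to a variable of the block $w_i$ removes one factor $L_j(w_i)$. Up to a constant, it multiplies this bound by at most $\max_j\rho_{i,j}^{-1}\le e^{U/D_i}$. Since $I$ is light, we obtain
\[
|\partial^IP(w_1,\ldots,w_m)|\ll e^U\max_{J\in\mathcal J}|\Lambda_J(P)|\,e^{\gamma(J)U}.
\]
We now use~\eqref{eq:auxiliary}. If $J\notin\mathcal J'$, then $|\Lambda_J(P)|\ll e^{\varepsilon mU}$ and $\gamma(J)\le-4\varepsilon m$. If $J\in\mathcal J'$, then $|\Lambda_J(P)|\le e^{-2mU}$ and $\gamma(J)\le m$. Therefore
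\[
|\partial^IP(w_1,\ldots,w_m)|\ll e^{(1-3\varepsilon m)U}.
\]
The left-hand side is an integer and $3\varepsilon m>1$, so it is zero for large $U$. As a function of the $t_{i,l}$, the expression $\partial^IP(w_1,\ldots,w_m)$ is a polynomial of degree at most $D_i$ in each $t_{i,l}$. It vanishes on the whole grid, hence identically.
\end{proof}

\subsection{Conclusion}
By Lemma~\ref{lemmvanishing} and linearity, $\partial^IP^*$ vanishes identically on $H_1\times\cdots\times H_m$ for every light $I$. On the other hand, Lemma~\ref{lemmheight} and~\eqref{eq:degrees} give $D_ih(H_i)\ge c_0U$ for all $i$. By~\eqref{eq:small} and the bound $D_1\le2^A$, we have
\[
C_0(\log|P^*|+D_1)\le c_0U
\]
when $U$ is large. The generalized Roth lemma then applies to $P^*$ and gives a contradiction. Hence $\mathcal X$ is sparse. This proves Proposition~\ref{prophyperplanes}, and with it Proposition~\ref{propsubspace} and Theorem~\ref{theomain}.\qed

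\end{document}
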